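\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref,color}
\hypersetup{colorlinks=true,citecolor=red,linkcolor=red,urlcolor=red}

\newcommand{\e}{\mathrm{e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cls}{\mathcal{C}}
\newcommand{\gen}{\mathcal{G}}
\newcommand{\simplex}{\mathcal{P}}
\newcommand{\cone}{\mathcal{K}}
\newcommand{\Potts}{\mathrm{Potts}}
\newcommand{\OPT}{\mathrm{OPT}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A Dichotomy for Distributed Sampling\\
{(Logarithmic Rounds or NP-Hardness for General Spin Systems)}}
\author{Claude}
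\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask which distributions that can be sampled in polynomial time can also be sampled by a fast distributed algorithm. For proper colorings and other spin systems, $O(\log n)$-round samplers have been obtained by parallelizing particular Markov chains. Algorithms and matching hardness results are known for antiferromagnetic systems with two spins, but no such theory has been available for general spin systems.

We prove a dichotomy for every class of bounded-degree spin systems that satisfies standard regularity conditions, with any number of spins. Perturb the class by adding a matching of edges of strength at most $\epsilon$. Then exactly one of the following holds:
\begin{itemize}
\item for some $\epsilon>0$, the perturbed class can be sampled in $O(\log n)$ rounds, and its Glauber dynamics mixes in $O(n\log n)$ steps;
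\item for every $\epsilon>0$, sampling the perturbed class is NP-hard, takes $\Omega(n/\log n)$ rounds even with unbounded local computation, and takes exponential time by any local Markov chain.
\end{itemize}
The first case occurs if and only if the class is spectrally independent.

For proper colorings and the antiferromagnetic Potts model, it suffices to raise the maximum degree by one in place of the perturbation. In particular, let $q\ge\Delta+2$ and assume $\mathsf{NP}\neq\mathsf{RP}$. If \emph{any} polynomial-time algorithm samples extensions of partial $q$-colorings at maximum degree $\Delta+1$, then at maximum degree $\Delta$ the Glauber dynamics mixes optimally and $O(\log n)$ rounds suffice.
\end{abstract}

\setcounter{page}{0} \thispagestyle{empty} \vfill
\pagebreak

\section{Introduction}
A spin system assigns to each vertex of a graph one of $q$ spins, with probability proportional to a product of vertex and edge weights. The basic example with many spins is the uniform distribution on proper $q$-colorings. The basic sampler is the \emph{Glauber dynamics}, which repeatedly resamples the spin of a random vertex given its neighbors. For colorings of graphs with $n$ vertices and maximum degree $\Delta$, it mixes in $O(n\log n)$ steps when $q\ge(2+\delta)\Delta$~\cite{Jer95,SS97}, and it is conjectured to mix rapidly whenever $q\ge\Delta+2$. For large $\Delta$, rapid mixing has recently been proved for $q\ge(1+1/\e+\delta)\Delta$ on all graphs~\cite{Yan26}, and for $q\ge(1+\delta)\Delta$ at girth five~\cite{CL26}.

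In distributed sampling, the graph is also the communication network. In the $\mathsf{LOCAL}$ model, the vertices have private randomness and exchange messages with their neighbors in synchronous rounds, and each outputs its own spin. Feng, Hayes and Yin~\cite{FHY18} and Fischer and Ghaffari~\cite{FG18} showed that $O(\log n)$ rounds suffice for colorings with $q\ge(2+\delta)\Delta$, matching a lower bound of Feng, Sun and Yin~\cite{FSY17}.

The question behind these works is how far sequential sampling can be parallelized. We consider it for arbitrary algorithms. If a spin system can be sampled in polynomial time, by whatever method, can it be sampled in $O(\log n)$ rounds? Conversely, does a fast $\mathsf{LOCAL}$ sampler, whose local computation is unbounded, imply a fast sequential one? Three lines of work bear on this.

\vspace{6pt}
\noindent\emph{Parallelizing a given chain:}
Single-site dynamics can be simulated with near-optimal speedup under Lipschitz or Dobrushin-type conditions~\cite{FHY21,LY22}, and the flip dynamics for colorings has a distributed version~\cite{CFV23}. These results start from a chain that is already known to mix optimally.

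\vspace{6pt}
\noindent\emph{Reductions between local problems:}
Feng and Yin~\cite{FY18} showed that distributed sampling, distributed inference and a form of strong spatial mixing are equivalent up to polylogarithmic factors, for instances in which some vertices may be pinned. Their equivalences stay within the $\mathsf{LOCAL}$ model. On general graphs they do not give efficient sequential algorithms.

\vspace{6pt}
\noindent\emph{Hardness from non-uniqueness on trees:}
For the hardcore model, the sequential and distributed thresholds are known to coincide, because both have been computed. Below the uniqueness threshold of the regular tree, the Glauber dynamics mixes optimally~\cite{Wei06,ALO20,CLV21}. Above it, sampling is NP-hard~\cite{Sly10,SS14,GSV16} and needs polynomially many rounds~\cite{FSY17}. The sequential picture extends to all antiferromagnetic two-spin systems~\cite{LLY13,SS14}. With more spins, the tree is not always the worst case~\cite{Sly08}. Hardness is known in special cases, such as colorings with even $q<\Delta$~\cite{GSV15}, through a detailed analysis of random bipartite graphs. To our knowledge, it was not known even for the antiferromagnetic Potts model that there is a single threshold separating optimal mixing from NP-hardness.

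\subsection{Main results}
We show that the thresholds coincide in general, without computing any of them.

\begin{definition}
A class of spin systems is \emph{easy} if, on every $n$-vertex instance and for every error $0<\delta<1/2$ in total variation distance:
\begin{itemize}
\item the Glauber dynamics mixes in $O(n\log\frac n\delta)$ steps;
\item a distributed algorithm samples in $O(\log\frac n\delta)$ rounds, with messages of $O(\log\frac n\delta)$ bits.
\end{itemize}
The class is \emph{hard} if there is a constant $c>0$ for which all of the following hold:
\begin{itemize}
\item[(H1)] unless $\mathsf{NP}=\mathsf{RP}$, no randomized polynomial-time algorithm samples within distance $1/4$, or approximates the partition function within a factor $\e^{cn}$;
\item[(H2)] on infinitely many instances, every $\mathsf{LOCAL}$ algorithm that samples within distance $1/4$ takes at least $cn/\log n$ rounds;
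\item[(H3)] on infinitely many instances, every Markov chain that has the Gibbs distribution as a stationary distribution, and changes at most $cn$ spins per step, has mixing time at least $\e^{cn}$.
\end{itemize}
\end{definition}

An edge is \emph{$\epsilon$-weak} if its weights are positive and within a factor $1+\epsilon$ of one another. For a class $\cls$, let $\cls^\epsilon$ consist of the systems obtained by taking a disjoint union of pinned members of $\cls$ and adding a matching of $\epsilon$-weak edges. The \emph{susceptibility} of a system $H$ with Gibbs distribution $\mu$ is
\[
\chi(H)\triangleq\max\Big\{\Var_\mu\Big(\sum_v f_v(\sigma_v)\Big)\;\Big|\; f_v\in\mathbb R^q,\ \sum_v\|f_v\|_2^2=1\Big\}.
\]
Let $\chi(\cls)$ be its supremum over all pinnings of all members of $\cls$.

Our first theorem applies to \emph{tame} classes (Definition~\ref{def:tame}). These include every bounded-degree class whose weights are bounded and bounded away from zero, the hardcore model at fixed degree and fugacity, and colorings with fixed $q\ge\Delta+2$. For a tame class, $\chi(\cls)<\infty$ is the same as \emph{spectral independence}~\cite{ALO20}.

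\begin{theorem}\label{thm:main-1}
Let $\cls$ be a tame class of spin systems.
\begin{itemize}
\item If $\chi(\cls)<\infty$, then $\cls^\epsilon$ is easy for some $\epsilon>0$.
\item If $\chi(\cls)=\infty$, then $\cls^\epsilon$ is hard for every $\epsilon>0$.
\end{itemize}
\end{theorem}

Thus, if $\mathsf{NP}\ne\mathsf{RP}$, a polynomial-time sampler that tolerates some small perturbation can always be replaced by an $O(\log n)$-round sampler. Unconditionally, such a robust sampler with $o(n/\log n)$ rounds can be replaced by one with $O(\log n)$ rounds, and it forces the Glauber dynamics to mix optimally.

Spectral independence was known to be necessary for an optimal relaxation time of the Glauber dynamics~\cite{AJK24}. Theorem~\ref{thm:main-1} shows that it is necessary for every robust algorithm. Some perturbation is needed for this: at its critical fugacity the hardcore model mixes in polynomial time, but not in $O(n\log n)$ steps~\cite{CCYZ25}.

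For colorings and the Potts model, the perturbation can be built from edges of the model itself. Let $\Potts(q,\beta,\Delta)$ be the class of $q$-spin systems on graphs of maximum degree at most $\Delta$ in which monochromatic edges have weight $\beta$, other edges have weight $1$, and some vertices may be pinned. The case $\beta=0$ is the uniform distribution on extensions of a partial proper coloring.

\begin{theorem}\label{thm:main-2}
Let $q,\Delta\ge2$ and $0\le\beta<1$, with $q\ge\Delta+2$ if $\beta=0$. Then $\Potts(q,\beta,\Delta)$ is easy or $\Potts(q,\beta,\Delta+1)$ is hard.
\end{theorem}

So for each $q$ and $0<\beta<1$ there is at most one degree at which the model is neither easy nor hard. For colorings, the conjecture on the Glauber dynamics, in its optimal form for bounded degree, reduces to much weaker statements.

\begin{corollary}
Let $\Delta\ge2$ and $q\ge\Delta+2$. Suppose that extensions of partial $q$-colorings, at maximum degree $\Delta+1$, can be sampled in one of the following ways:
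\begin{itemize}
\item in polynomial time, and $\mathsf{NP}\ne\mathsf{RP}$;
\item in $o(n/\log n)$ rounds of the $\mathsf{LOCAL}$ model;
\item by a Markov chain that changes $o(n)$ colors per step and mixes in time $\e^{o(n)}$.
\end{itemize}
Then at maximum degree $\Delta$, the Glauber dynamics for $q$-colorings mixes in $O(n\log n)$ steps, and $q$-colorings can be sampled in $O(\log n)$ rounds.
\end{corollary}

These results do not locate the threshold for colorings. Their constants depend on the class, and in particular on $\Delta$.

The main new step is that \emph{one} finite system $H$ with large susceptibility produces long-range order when its copies are joined by weak edges (Theorem~\ref{thm:lro}). We need no other information about $H$. We add the edges greedily while tracking a moment generating function. Without long-range order this function would stay positive, whereas it must end at zero.

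Adding one edge at a time is in the spirit of the cavity method~\cite{ASS03}. The reduction from \textsc{Max-Cut} through gadgets whose terminals are nearly independent given a phase is due to Sly~\cite{Sly10}; see also~\cite{SS14,CGG16}. Such gadgets were first used for distributed lower bounds in~\cite{FSY17}. We obtain our gadgets from de Finetti's theorem rather than from moment calculations on random graphs. The easy side rests on the theorem of Chen, Liu and Vigoda~\cite{CLV21}, together with a trickle-down argument in the style of~\cite{AKV24,CCC25}.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} contains preliminaries, and Section~\ref{sec:easy} treats bounded susceptibility. Section~\ref{sec:lro} derives long-range order from large susceptibility. Section~\ref{sec:hard} derives the lower bounds from long-range order, and completes the proofs of Theorems~\ref{thm:main-1} and~\ref{thm:main-2}.

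\section{Preliminaries}\label{sec:prelim}

\subsection{Spin systems}
Fix $q\ge2$. A \emph{spin system} $H$ consists of a graph $(V,E)$, in which parallel edges are allowed, together with nonnegative vectors $h_v\in\mathbb R^q$ and nonnegative matrices $A_{uv}\in\mathbb R^{q\times q}$. A configuration $\sigma\in[q]^V$ has weight
\[
\prod_{v\in V}h_v(\sigma_v)\prod_{uv\in E}A_{uv}(\sigma_u,\sigma_v),
\]
and is \emph{feasible} if this weight is positive. The \emph{partition function} $Z(H)>0$ is the total weight. The \emph{Gibbs distribution} $\mu$ is the weight divided by $Z(H)$.

A \emph{pinning} conditions $\mu$ on the spins of a set of vertices. The result is a spin system on the remaining vertices. A system is \emph{permissive} if, for every vertex $v$ and arbitrary spins on its neighbors, some spin $c$ has $h_v(c)\prod_uA_{vu}(c,\sigma_u)>0$.

\begin{definition}\label{def:tame}
A class is \emph{tame} if there are $\Delta$ and $b>0$ such that every member has maximum degree at most $\Delta$, has all nonzero weights in $[b,1]$, is permissive, and has an irreducible Glauber dynamics under every pinning.
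\end{definition}

In a tame class, every nonzero marginal under every pinning is at least some $b'=b'(q,\Delta,b)>0$. To see this, condition on the spins outside $v$ and its neighbors, give $v$ any spin of positive vertex weight, and choose the spins of the neighbors one by one. If $\cls$ is tame and $\epsilon\le1$, then $\cls^\epsilon$ is tame, after rescaling the weak edges.

\subsection{Mixing and spectral independence}
The influence matrix of $\mu$ is obtained from the covariance matrix of the indicators $\one[\sigma_v=c]$ by deleting the diagonal blocks and dividing each row by the corresponding marginal. Its largest eigenvalue is therefore between $\chi-1$ and $\chi/b'$. Spectral independence asks that this eigenvalue be bounded under all pinnings. Write $\Var_v$ for the variance given all spins except $\sigma_v$.

\begin{theorem}[Chen, Liu and Vigoda~\cite{CLV21}; see also~\cite{BCC22}]\label{thm:clv}
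If $\cls$ is tame and $\chi(\cls)<\infty$, then there is $C\ge1$ such that the following holds for every pinning of every member. With $n$ unpinned vertices, the Glauber dynamics mixes to distance $\delta<1/2$ within $Cn\log\frac n\delta$ steps, and every function $F$ satisfies
\begin{align}\label{eq:poincare}
\Var(F)\le C\sum_v\E[\Var_v(F)].
\end{align}
\end{theorem}

\subsection{Mixtures of product distributions}
Let $\simplex$ be the set of probability vectors on $[q]$. For a probability measure $\nu$ on probability vectors, let $\nu^{(t)}\triangleq\int m^{\otimes t}\,\nu(dm)$. This is the law of $t$ spins that are i.i.d.\ given a random $m\sim\nu$. Distances between laws are in total variation. The following consequence of Ramsey's theorem is standard.

\begin{lemma}\label{lem:definetti}
Let $X^1,X^2,\ldots$ be random vectors over a fixed finite alphabet, with lengths tending to infinity. There is a measure $\nu$ such that for every $t$ and $\zeta>0$, some $X^k$ has $t$ distinct coordinates whose joint law is within $\zeta$ of $\nu^{(t)}$.
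\end{lemma}
\begin{proof}
Fix $j$, and partition the laws of $j$-tuples into finitely many cells of diameter at most $1/j$. By Ramsey's theorem, some $X^k$ has coordinates $Y_1,\ldots,Y_{2j}$ all of whose increasing $j$-tuples have laws in one cell. An increasing $t$-tuple among $Y_1,\ldots,Y_j$ extends to a $j$-tuple by appending later coordinates. So its law is within $1/j$ of that of $(Y_1,\ldots,Y_t)$.

Let $j\to\infty$ along a subsequence on which all finite-dimensional laws converge. The limit is an infinite random sequence all of whose subsequences have the same law. By Ryll-Nardzewski's form of de Finetti's theorem~\cite[Theorem~1.1]{Kal05}, such a sequence is a mixture of i.i.d.\ sequences.
\end{proof}

\section{Distributed Sampling When the Susceptibility Is Bounded}\label{sec:easy}
This section proves the first part of Theorem~\ref{thm:main-1}.

\begin{theorem}\label{thm:easy}
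If $\cls$ is tame and $\chi(\cls)<\infty$, then $\cls$ is easy, and so is $\cls^\epsilon$ for some $\epsilon>0$.
\end{theorem}

We first show that bounded susceptibility survives a small perturbation.

\begin{lemma}\label{lem:stable}
Let $C$ be the constant of Theorem~\ref{thm:clv} for $\cls$, and let $\epsilon=1/(12C)$. Then $\chi(\cls^\epsilon)\le12C$.
\end{lemma}
\begin{proof}
Consider a pinning of a member of $\cls^\epsilon$. Partition its vertices into \emph{blocks}: the remaining weak edges, and singletons. An \emph{atom} $x$ is a block together with an assignment to it, and $\one_x$ is the indicator of that assignment. The distribution can be written as $\mu_\epsilon$, where
\[
\mu_t\propto\mu_0\exp\Big(t\sum_xw_x\one_x\Big),\qquad 0\le w_x\le1,
\]
and $\mu_0$ is a product of pinned members of $\cls$. Inequality~\eqref{eq:poincare} tensorizes, so it holds for every pinning of $\mu_0$.

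For a function $F=\sum_xg_x\one_x$ and a feasible pinning $\omega$ of some blocks, put
\[
V_t(\omega)=\Var_{\mu_t^\omega}(F),\qquad N_t(\omega)=\sum_x\mu_t^\omega(x)g_x^2.
\]
Blocks have at most two vertices, so~\eqref{eq:poincare} gives $V_0\le2CN_0$. Let $k(t)=3C/(1-6Ct)$, which satisfies $k'=2k^2$. We claim that $V_t\le k(t)N_t$ for all $t\le\epsilon$, all $\omega$ and all $g$.

Otherwise, by compactness, there is a first time $t>0$ at which $V_t(\omega)=k(t)N_t(\omega)>0$ for some $\omega$ and $g$. At this time the claimed inequality holds for all pinnings and functions. Write $\mu=\mu_t^\omega$ and $r_x=\E_\mu[F\mid x]-\E_\mu[F]$, for atoms of positive probability. By Cauchy--Schwarz,
\[
\sum_x\mu(x)r_x^2=\Cov_\mu\Big(F,\sum_xr_x\one_x\Big)\le\Big(V_t(\omega)\,k\sum_x\mu(x)r_x^2\Big)^{1/2}.
\]
Hence $\sum_x\mu(x)r_x^2\le kV_t(\omega)=k^2N_t(\omega)$.

For a fixed function $\phi$, we have $\frac{d}{dt}\E_\mu[\phi]=\sum_xw_x\mu(x)(\E_\mu[\phi\mid x]-\E_\mu[\phi])$. Therefore
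\[
\frac{d}{dt}(V-kN)(\omega)=\sum_xw_x\mu(x)\Big[(V-kN)(\omega\cup x)-(V-kN)(\omega)+r_x^2\Big]-k'N(\omega).
\]
The right side is at most $(k^2-k')N(\omega)<0$. This contradicts the choice of $t$ and proves the claim.

Finally, $k(\epsilon)=6C$, and $F=\sum_vf_v(\sigma_v)$ has $N\le2\sum_v\|f_v\|_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:easy}]
By Lemma~\ref{lem:stable}, Theorem~\ref{thm:clv} applies to $\cls^\epsilon\supseteq\cls$. It remains to simulate the dynamics, which is standard for bounded degree~\cite{FHY18}. Let $\Delta$ be the maximum degree.

Start from an arbitrary configuration, and update each vertex at the rings of a rate-one Poisson clock. By permissiveness, the configuration is feasible once every vertex has been updated. So by Theorem~\ref{thm:clv}, it is within distance $\delta/3$ of $\mu$ at some time $t=O(\log\frac n\delta)$.

In each round, every vertex announces its spin and the time of its next update. It performs that update if the time precedes those announced by all its neighbors. The number of rounds is at most the length of the longest sequence of updates with increasing times in which consecutive vertices are equal or adjacent. The expected number of such sequences of length $k$ is at most $n((\Delta+1)t)^k/k!$, which is below $\delta/3$ for some $k=O(\log\frac n\delta)$. Rounding the times to $O(\log\frac n\delta)$ bits preserves their order except with probability $\delta/3$.
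\end{proof}

\section{Long-Range Order from Large Susceptibility}\label{sec:lro}

\subsection{Couplers}
One family of weak edges serves for both main theorems. Fix $0\le\beta<1$ with $(q,\beta)\neq(2,0)$, and fix $0<\epsilon\le1$. Put
\[
a=1-\beta,\qquad\theta=\frac a{q-a}\in(0,1),\qquad M=\frac{J-aI}{q-a},
\]
where $J$ is the all-ones matrix. So $M$ is the Potts edge matrix, normalized to be stochastic. For $m\in\simplex$,
\begin{align}\label{eq:power}
M^im=\tfrac1q\one+(-\theta)^i\big(m-\tfrac1q\one\big).
\end{align}
Fix $\ell\ge2$ with $q\theta^\ell<1$ and $(1+q\theta^\ell)^2\le(1+\epsilon)(1-q\theta^\ell)^2$.

\begin{definition}
A \emph{coupler} is a matrix $W=M^i\diag(d)M^j$ with $i,j\ge\ell$, where either $d=\one$, or
\[
d=qM^le_c=\one+(-\theta)^l(qe_c-\one)\qquad\text{for some }l\ge1\text{ and }c\in[q].
\]
\end{definition}

By~\eqref{eq:power}, the entries of $qM^i$ and $qM^j$ lie within $q\theta^\ell$ of $1$. So every coupler is $\epsilon$-weak.

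A coupler is also the effective interaction of a small Potts tree. Take a hub, and join it to the two endpoints by paths of lengths $i$ and $j$. In the second case, also join it by a path of length $l$ to a vertex pinned to $c$. Summing over the internal spins gives a constant multiple of $W$. The tree has maximum degree at most three, and it uses one edge at each endpoint.

For a spin system $H$, let $\gen(H)$ be the class of systems obtained from disjoint copies of $H$ by adding couplers on a matching. A vertex is \emph{free} if it is not covered by the matching.

\begin{definition}
The class $\gen(H)$ has \emph{long-range order} if there is a probability measure $\nu$ on $\simplex$, not a point mass, with the following property. For every $t$ and $\zeta>0$, some member of $\gen(H)$ has $t$ distinct free vertices whose joint law is within $\zeta$ of $\nu^{(t)}$.
\end{definition}

Choose even integers $l\ge2$ and $i\ge\ell$ such that
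\[
\eta\triangleq\theta^l\le\frac1{100q},\qquad\tau\triangleq\theta^i\le\frac{\eta}{8q}.
\]
For $c\in[q]$, let $W_c$ be the coupler $M^i\diag(\one+\eta(qe_c-\one))M^i$.

\begin{theorem}\label{thm:lro}
If a spin system $H$ has $\chi(H)>256/\tau^2$, then $\gen(H)$ has long-range order.
\end{theorem}

The threshold depends only on $q$, $\beta$ and $\epsilon$. The rest of this section proves the theorem.

\subsection{The effect of one coupler}
We will compare a Gibbs distribution with two opposite exponential tilts of it. If two vertices are independent under the Gibbs distribution, then a suitable coupler between them gains an amount that is \emph{quadratic} in the displacement caused by the tilts. Removing the tilts from the two vertices loses an amount that is \emph{linear} in this displacement. The net loss is therefore bounded, whatever the displacement is.

Write $\pi(\phi)$ for the expectation of $\phi$ under $\pi$, and regard $W_c$ as a function on $[q]^2$.

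\begin{lemma}\label{lem:one}
Let $p\in\simplex$, and let $\nu_+,\nu_-$ be probability measures on $\simplex$. Put $\pi_0=p\otimes p$ and $\pi_\pm=\nu_\pm^{(2)}$. Let $\lambda>0$, $f\in\mathbb R^q$, and $g(j,k)=f(j)+f(k)$. Then some $c\in[q]$ satisfies
\begin{align}\label{eq:one}
\log\pi_+(W_c\e^{-\lambda g})+\log\pi_-(W_c\e^{\lambda g})-2\log\pi_0(W_c)\ge-\frac{512\lambda^2\|f\|_2^2}{\tau^2}.
\end{align}
\end{lemma}
\begin{proof}
Let $D_\pm^2=\int\|m-p\|_2^2\,\nu_\pm(dm)$ and $D^2=D_+^2+D_-^2$.

\begin{claim}\label{clm:gain}
Some $c$ satisfies $\log\pi_+(W_c)+\log\pi_-(W_c)-2\log\pi_0(W_c)\ge q\tau^2D^2/4$.
\end{claim}

Take this $c$, and write $W=W_c$ and $\bar g=\pi_0(Wg)/\pi_0(W)$. By Jensen's inequality,
\[
\log\pi_\pm(W\e^{\mp\lambda g})\ge\log\pi_\pm(W)\mp\lambda\bar g-\lambda\frac{|\pi_\pm(W(g-\bar g))|}{\pi_\pm(W)}.
\]
We bound the last fraction using four facts: $\pi_0(W(g-\bar g))=0$; the entries of $W$ are within a factor $2$ of each other; $|g-\bar g|\le4\|f\|_2$; and $\|\pi_\pm-\pi_0\|_1\le2\sqrt q\,D_\pm$. They show that the fraction is at most $16\sqrt q\,\|f\|_2D_\pm$.

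Add the two inequalities. The terms $\mp\lambda\bar g$ cancel, so the left side of~\eqref{eq:one} is at least
\[
\frac{q\tau^2}4D^2-16\sqrt{2q}\,\lambda\|f\|_2D.
\]
Minimizing over $D$ gives~\eqref{eq:one}.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:gain}]
Let $x=qM^ip$ and $z=z(m)=q\tau(m-p)$, so that $qM^im=x+z$ and $\sum_jz_j=0$. Put
\[
\bar z_\pm=\int z\,d\nu_\pm,\qquad I_\pm=\int\|z\|_2^2\,d\nu_\pm=q^2\tau^2D_\pm^2.
\]
Choose $c$ to maximize the $c$-th coordinate of $y=\bar z_++\bar z_-$. The coordinates of $y$ sum to zero, so $y_c\ge\|y\|_1/(2q)$.

Let $d=\one+\eta(qe_c-\one)$, $S=\sum_jd_jx_j^2$, and $\kappa_j=d_jx_j-1$. Then
\[
q^2\langle m,W_cm\rangle=\sum_jd_j(x_j+z_j)^2=S+2\langle\kappa,z\rangle+\sum_jd_jz_j^2.
\]
Hence $\pi_\pm(W_c)/\pi_0(W_c)=1+\alpha_\pm$, where
\[
\alpha_\pm=\frac1S\Big(2\langle\kappa,\bar z_\pm\rangle+\int\sum_jd_jz_j^2\,d\nu_\pm\Big).
\]
Our choice of $\eta$ and $\tau$ gives $|d_j-1|\le0.01$, $|x_j-1|\le\eta/8$, $\|z\|_2\le0.01$, and $q/2\le S\le2q$. Also $\kappa=\eta(qe_c-\one)+\kappa'$ with $\|\kappa'\|_\infty\le\eta/4$. It follows that
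\[
\langle\kappa,y\rangle\ge\eta qy_c-\tfrac\eta4\|y\|_1\ge0,\qquad\text{and so}\qquad\alpha_++\alpha_-\ge\frac{0.99(I_++I_-)}{2q}.
\]
Since $\|\kappa\|_\infty\le0.02$, we also have
\[
|\alpha_\pm|\le\frac2q\big(0.04\sqrt q+0.0101\big)\sqrt{I_\pm}\le0.11\sqrt{I_\pm/q}\le\tfrac12.
\]
Now $\log(1+\alpha)\ge\alpha-\alpha^2$ for $|\alpha|\le\frac12$. The two logarithms therefore sum to at least $(I_++I_-)/(4q)=q\tau^2D^2/4$.
\end{proof}

\subsection{Proof of long-range order (Theorem~\ref{thm:lro})}
Suppose that $\gen(H)$ does not have long-range order. Then pairs of vertices to which Lemma~\ref{lem:one} nearly applies are always available.

\begin{claim}\label{clm:pair}
For every $\zeta>0$ there is $k\ge2$ with the following property. Let $\mu$ be the Gibbs distribution of a member of $\gen(H)$, let $\mu_+,\mu_-$ be any two distributions on its configurations, and let $U$ be a set of at least $k$ free vertices. Then there are distinct $u,v\in U$, and $p,\nu_+,\nu_-$, such that the laws of $(\sigma_u,\sigma_v)$ under $\mu$ and $\mu_\pm$ are within $\zeta$ of $p\otimes p$ and $\nu_\pm^{(2)}$, respectively.
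\end{claim}
\begin{proof}
Otherwise there are counterexamples with $|U|\to\infty$. In each, draw independent samples from $\mu,\mu_+,\mu_-$, and view their restrictions to $U$ as one vector over the alphabet $[q]^3$. Apply Lemma~\ref{lem:definetti}, and let $\nu_0,\nu_+,\nu_-$ be the three projections of the resulting measure. As there is no long-range order, $\nu_0$ is a point mass at some $p$. Taking $t=2$ gives a contradiction.
\end{proof}

Let $F=\sum_vf_v(\sigma_v)$ attain $\chi(H)$, and fix $K$ with $256/\tau^2<K<\chi(H)$. As $\lambda\to0$, we have $\log\E[\e^{\lambda F}]+\log\E[\e^{-\lambda F}]=(\chi(H)+o(1))\lambda^2$. Fix $\lambda>0$ for which this quantity is at least $K\lambda^2$.

Start with $N$ disjoint copies of $H$. Each vertex $u$ has a \emph{type}, namely the vertex of $H$ that it copies, and we write $f_u$ for the vector of its type. We add couplers one at a time. If $\mu$ is the current Gibbs distribution and $U$ is the current set of free vertices, put
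\[
F_U=\sum_{u\in U}f_u(\sigma_u),\qquad\Lambda=\log\E_\mu[\e^{\lambda F_U}]+\log\E_\mu[\e^{-\lambda F_U}].
\]
Initially $\Lambda\ge NK\lambda^2$.

Let $\mu_\pm\propto\mu\,\e^{\pm\lambda F_U}$. Suppose we add the coupler $W_c$ between two free vertices $u,v$ of the same type, and remove them from $U$. Then $\Lambda$ changes by exactly the left side of~\eqref{eq:one}, where $f=f_u$, and $\pi_0,\pi_\pm$ are the laws of $(\sigma_u,\sigma_v)$ under $\mu,\mu_\pm$. That expression is uniformly continuous in the three laws, because $W_c$ is positive.

Fix $\zeta'>0$. By Claim~\ref{clm:pair} and Lemma~\ref{lem:one}, there is $k$, independent of $N$, with the following property. Whenever some type has at least $k$ free vertices, we can add a coupler between two of them so that $\Lambda$ decreases by at most
\[
512\lambda^2\|f_u\|_2^2/\tau^2+\zeta'.
\]
Repeat this until every type has fewer than $k$ free vertices. There are at most $N/2$ steps for each type, and $\sum_{v\in V(H)}\|f_v\|_2^2=1$. So at the end,
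\[
\Lambda\ge N\Big(\lambda^2\big(K-256/\tau^2\big)-\zeta'|V(H)|\Big).
\]
On the other hand, at the end $|F_U|\le k|V(H)|$, so $\Lambda\le2\lambda k|V(H)|$. Choosing $\zeta'$ small and then $N$ large gives a contradiction. \qed

\section{Lower Bounds from Long-Range Order}\label{sec:hard}

\begin{theorem}\label{thm:hard}
If $\gen(H)$ has long-range order, then $\gen(H)$ is hard. The same holds if each coupler is replaced by its Potts tree.
\end{theorem}

The main theorems follow at once.

\begin{proof}[Proof of Theorems~\ref{thm:main-1} and~\ref{thm:main-2}]
When the susceptibility is finite, Theorem~\ref{thm:easy} applies. For Theorem~\ref{thm:main-2}, note that $\Potts(q,\beta,\Delta)$ is tame once the pinned vertices are absorbed into the vertex weights. For $\beta=0$, irreducibility uses $q\ge\Delta+2$~\cite{Jer95}.

When the susceptibility is infinite, some pinned member $H$ has $\chi(H)>256/\tau^2$. By Theorems~\ref{thm:lro} and~\ref{thm:hard}, $\gen(H)$ is hard. For Theorem~\ref{thm:main-1}, use the couplers with $\beta=1/2$ and parameter $\min\{\epsilon,1\}$, so that $\gen(H)\subseteq\cls^\epsilon$. For Theorem~\ref{thm:main-2}, use the given $\beta$ and $\epsilon=1$. Replacing the couplers by their trees then gives members of $\Potts(q,\beta,\Delta+1)$.
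\end{proof}

To prove Theorem~\ref{thm:hard}, we regard the random vector $m\sim\nu$ as the \emph{phase} of a gadget. The phases may form a continuum, and they need not have any symmetry. We first show that couplers can make one coordinate of the phase behave as an antiferromagnetic Ising spin.

\subsection{Interactions between phases}
Consider two gadgets in phases $m$ and $m'$, whose terminals are i.i.d.\ given the phases. A coupler $W$ between the gadgets contributes the \emph{energy} $\log\langle m,Wm'\rangle$. A coupler between two terminals of one gadget contributes $\log\langle m,Wm\rangle$ or $\log\langle m',Wm'\rangle$. A \emph{link} is a finite collection of such couplers on distinct terminals, and its energy is the sum of their energies.

\begin{lemma}\label{lem:link}
Let $r\in[q]$, let $s(m)$ be an affine function of $m_r$, and let $\gamma>0$. There are arbitrarily large $T$ for which some link, invariant under exchanging the two gadgets, has energy within $\gamma T/2$ of $\kappa-Ts(m)s(m')$ for all $m,m'\in\simplex$. Here $\kappa$ is a constant depending on the link.
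\end{lemma}
\begin{proof}
Let $\cone$ be the uniform closure of the convex cone generated by all coupler energies and all real constants. Write $x=m-\frac1q\one$ and $x'=m'-\frac1q\one$. For a coupler with exponents $i,j$, put $\rho=(-\theta)^i$ and $\rho'=(-\theta)^j$. We take $j\in\{i,i+1\}$ and let $i\to\infty$.

If $d=\one$, then by~\eqref{eq:power} the energy is $\log(1+q\rho\rho'\langle x,x'\rangle)$ up to a constant. The product $\rho\rho'$ can have either sign. Dividing by $|\rho\rho'|$ shows that $\pm\langle x,x'\rangle\in\cone$. With both ends on one gadget, we get $\pm\langle x,x\rangle\in\cone$.

Next take $l=1$ and $c=r$, so that $d$ is proportional to $\one-ae_r$. Up to a constant, the energy is
\begin{align}
&\log\Big(1-q\theta(\rho x_r+\rho'x'_r)+\frac{q^2\rho\rho'}{q-a}\langle x,x'\rangle-q^2\theta\rho\rho'x_rx'_r\Big)\notag\\
&\quad=-q\theta(\rho x_r+\rho'x'_r)+\frac{q^2\rho\rho'}{q-a}\langle x,x'\rangle-q^2\theta\Big[\rho\rho'x_rx'_r+\frac\theta2(\rho x_r+\rho'x'_r)^2\Big]+O(|\rho|^3).\label{eq:expand}
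\end{align}
Put both ends on one gadget, take $j=i$ of either parity, and divide by $|\rho|$. This gives $\pm x_r\in\cone$, and likewise $\pm x'_r\in\cone$. We may therefore cancel the first two terms of~\eqref{eq:expand} within $\cone$, and divide what remains by $\rho^2$. There are two useful cases.
\begin{itemize}
\item With both ends on one gadget and $j=i+1$, the bracket equals $-\rho^2x_r^2\big(\theta-\frac\theta2(1-\theta)^2\big)$. As $0<\theta<1$, this gives $x_r^2\in\cone$, and likewise $(x'_r)^2\in\cone$.
\item With one end on each gadget and $j=i$, we get $-(1+\theta)x_rx'_r-\frac\theta2\big(x_r^2+(x'_r)^2\big)\in\cone$.
\end{itemize}
Adding these shows that $-x_rx'_r\in\cone$. Together with the linear terms, this gives $-s(m)s(m')\in\cone$.

Approximate this function to within $\gamma/2$ by a constant plus a combination of coupler energies with positive rational coefficients. Clear the denominators, and add the mirror image of the resulting link on new terminals. Repeating the link makes $T$ as large as desired.
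\end{proof}

\subsection{Simulating an antiferromagnet}
From now on, $F$ denotes a graph with a proper edge coloring by $23$ colors. We replace each vertex of $F$ by a gadget and each edge by a link. The edge colors determine which terminals a link uses.

\begin{lemma}\label{lem:phase}
Suppose that $\gen(H)$ has long-range order, and let $0<\gamma<1$. There are constants $T\ge4$ and $\kappa$, a system $B\in\gen(H)$, a probability measure $\tilde\nu$ on $\simplex$, and a function $s$ with $|s|\le1$ on the support of $\tilde\nu$, such that
\begin{align}\label{eq:mass}
\tilde\nu(s\ge1-\gamma)\ge\e^{-\gamma T},\qquad\tilde\nu(s\le-1+\gamma)\ge\e^{-\gamma T},
\end{align}
and the following holds. For every $F$, replacing vertices by copies of $B$ and edges by a fixed link gives a system $G[F]\in\gen(H)$. There is a randomized \emph{readout} that maps each configuration $\sigma$ of $G[F]$ to phases $m=(m_x)_{x\in V(F)}$, with these properties.
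\begin{enumerate}
\item The readout uses an independent random seed for each vertex and each edge of $F$. The phase $m_x$ depends only on the seeds of $x$ and its incident edges, and on the spins in the gadgets of $x$ and its neighbors.
\item If $\sigma$ has the Gibbs distribution, then $m$ has density
\[
\frac1{\mathcal Z_F}\exp\Big(-T\sum_{xy\in E(F)}s(m_x)s(m_y)+R_F(m)\Big)
\]
with respect to $\tilde\nu^{\otimes V(F)}$. Moreover, $Z(G[F])=Z(B)^{|V(F)|}\e^{\kappa|E(F)|}\mathcal Z_F$.
\item The error $R_F$ is a sum over the components of $F$, and isolated vertices contribute zero. Deleting one edge changes it by at most $\gamma T$.
\end{enumerate}
The system $G[F]$, the readout and $R_F$ respect isomorphisms that preserve the edge colors.
\end{lemma}
\begin{proof}
For each free vertex $u$ that we use, introduce a \emph{terminal} spin drawn from $M^2(\sigma_u,\cdot)$. Let $\nu$ be the image under $m\mapsto M^2m$ of the measure that witnesses long-range order. Since $M^2$ is invertible and positive, $\nu$ is not a point mass, and every $\nu^{(t)}$ has full support. Choose $r$ such that $m_r$ is not constant on the support of $\nu$. Let $s$ be an affine function of $m_r$ whose minimum and maximum on that support are $-1$ and $1$.

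Take a link from Lemma~\ref{lem:link}, with $T\ge4$ so large that $\gamma T\ge2\log16$ and the two events in~\eqref{eq:mass} have $\nu$-measure at least $2\e^{-\gamma T}$. Suppose that the link uses $t_0$ terminals on each side, and let $t=23t_0$. By long-range order and full support, some $B\in\gen(H)$ has $t$ free vertices whose terminal spins $\xi\in[q]^t$ have a law of the form
\[
\psi(\xi)\,\nu^{(t)}(\xi),\qquad\tfrac12\le\psi\le2.
\]
Split the terminals into $23$ groups of size $t_0$, one for each edge color. For each edge of $F$, place the link on the corresponding groups of its two gadgets.

A coupler $W$ between two terminals induces the coupler $M^2WM^2$ between the underlying free vertices, and an unused terminal has no effect. So summing out the terminal spins gives a system $G[F]\in\gen(H)$.

The readout first draws the terminal spins from their conditional law given $\sigma$. This is done independently for each coupler and for each unused terminal. It then draws each $m_x$ from the posterior distribution, proportional to $m^{\otimes t}(\xi_x)\,\nu(dm)$. This gives property~1.

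Summing over $\sigma$ and $\xi$, the phases have unnormalized density $Z(B)^{|V(F)|}Y_F(m)$ with respect to $\nu^{\otimes V(F)}$, where
\[
Y_F(m)=\sum_\xi\ \prod_x\psi(\xi_x)\,m_x^{\otimes t}(\xi_x)\prod_{\text{couplers }W}W(\xi).
\]
If $F$ has no edges, this equals $\prod_x\bar\psi(m_x)$, where $\bar\psi(m)=\sum_{\xi\in[q]^t}\psi(\xi)m^{\otimes t}(\xi)\in[\frac12,2]$. Put $\tilde\nu=\bar\psi\,\nu$. This is a probability measure, and it satisfies~\eqref{eq:mass}. Define
\[
R_F(m)=\log\frac{Y_F(m)}{\prod_x\bar\psi(m_x)}+T\sum_{xy\in E(F)}s(m_x)s(m_y)-\kappa|E(F)|.
\]
This gives property~2 and the first sentence of property~3.

Now let $e=xy$ be an edge. In both $Y_F$ and $Y_{F-e}$, replace $\psi(\xi_x)$ and $\psi(\xi_y)$ by $1$. Each sum changes by a factor of at most $4$. After this replacement, the terminals of $e$ are independent of everything else, so the ratio of the two sums is the exponential of the energy of the link. Hence
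\[
|R_F-R_{F-e}|\le\log16+\gamma T/2\le\gamma T.\qedhere
\]
\end{proof}

\subsection{Proof of NP-hardness (H1)}
There is $\gamma_0>0$ for which it is NP-hard, given a cubic graph $F$ with edge set $E$ and an integer $k$, to distinguish whether its maximum cut $\OPT$ is at least $k$ or less than $k-\gamma_0|E|$~\cite{BK99}. Apply Lemma~\ref{lem:phase} with $\gamma=\min\{\gamma_0/10,1/200\}$, and color the edges of $F$ greedily. The system $G[F]$ has $n=\Theta(|E|)$ vertices, and it is built from fixed pieces in polynomial time.

Write $s_x=s(m_x)$. Round each $s_x$ independently to a sign with mean $s_x$. The expected size of the resulting cut is
\[
\mathrm{cut}(s)=\sum_{xy\in E}\frac{1-s_xs_y}2\le\OPT.
\]
The exponent in the density of the phases is $T(2\,\mathrm{cut}(s)-|E|)+R_F$, and $|R_F|\le\gamma T|E|$.

To bound $\mathcal Z_F$ from below, restrict each $s_x$ to lie within $\gamma$ of its sign in a maximum cut. This loses at most $2\gamma T|E|$ in the exponent. By~\eqref{eq:mass}, the restricted set has measure at least $\e^{-\gamma T|E|}$. Thus
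\begin{align}\label{eq:cut}
-4\gamma T|E|\le\log\mathcal Z_F-T(2\,\OPT-|E|)\le\gamma T|E|.
\end{align}
The constants $T$, $\kappa$ and $\log Z(B)$ can be hard-wired to any fixed precision. So an approximation of $Z(G[F])$ within a factor $\e^{\gamma T|E|}$ determines $\OPT$ to within $3\gamma|E|$.

For sampling, \eqref{eq:cut} shows that $\mathrm{cut}(s)\le\OPT-3\gamma|E|$ has probability at most $\e^{-\gamma T|E|}$. By Chebyshev's inequality, the rounded cut therefore has size at least $\OPT-4\gamma|E|$ with probability $1-o(1)$.

The passage from $\sigma$ to the signs is described by finitely many fixed probabilities. Replace them by rationals so close that each sign changes with probability at most $\gamma/100$. By Markov's inequality, this changes the cut by more than $\gamma|E|$ with probability at most $0.02$. Hence a sampler with error $1/4$ yields a cut of size at least $\OPT-5\gamma|E|$ with probability at least $2/3$, for large $F$. Either algorithm would imply $\mathsf{NP}=\mathsf{RP}$.

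\subsection{Proof of the distributed and mixing lower bounds (H2, H3)}
Apply Lemma~\ref{lem:phase} with $\gamma=1/200$. For every large even $w$, there is a $20$-regular graph $X$ on $w/2$ vertices whose nontrivial eigenvalues lie in $[-10,10]$~\cite{Fri08}. Its Cartesian product with the path on $\{1,\ldots,L\}$ has maximum degree at most $22$. By Vizing's theorem, it has a proper edge coloring with $23$ colors.

Let $F$ be the bipartite double cover of this product, with the lifted edge coloring. Its vertices are triples $(u,i,b)$ with $b\in\{0,1\}$, and every edge changes $b$. \emph{Layer} $i$ consists of the $w$ vertices with second coordinate $i$. Each layer induces a $20$-regular graph with second largest eigenvalue at most $10$, and consecutive layers are joined by a perfect matching.

For $x=(u,i,b)$, put $y_x=(-1)^bs(m_x)$. Let $\bar y_i$ be the average of $y$ over layer $i$. The exponent in the density of the phases is now
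\[
T\sum_{xx'\in E(F)}y_xy_{x'}+R_F(m).
\]
The map $\iota$ that changes $b$ is a color-preserving automorphism of $F$, and it negates every $\bar y_i$.

\begin{lemma}\label{lem:peierls}
For each $i$, each of the following events has probability at most $\e^{-w}$:
\begin{enumerate}
\item $|\bar y_i|<3/4$;
\item $|\bar y_i|,|\bar y_{i+1}|\ge3/4$, and $\bar y_i,\bar y_{i+1}$ have opposite signs.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first event, condition on the phases outside layer $i$. Consider phases $m$ with $0\le\bar y_i<3/4$, and put $h=w(1-\bar y_i)\ge w/4$. Compare them with any phases $m'$ that agree with $m$ outside the layer and have $y'_x\ge1-\gamma$ throughout it.
\begin{itemize}
\item Inside the layer, the eigenvalue bound gives $\sum y_xy_{x'}\le5w+5w\bar y_i^2\le10w-5h$. The corresponding sum for $m'$ is at least $10w-20\gamma w$.
\item Each vertex has at most two edges leaving the layer. The sums over these edges differ by at most $2\sum_x|y_x-y'_x|\le2h+2\gamma w$.
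\item At most $12w$ edges touch the layer, and after they are deleted the error no longer depends on its phases. So $|R_F(m)-R_F(m')|\le24\gamma Tw$.
\end{itemize}
Thus the density at $m$ is at most $\exp(T(46\gamma w-3h))$ times the density at $m'$. By~\eqref{eq:mass}, the choices of $m'$ on the layer have measure at least $\e^{-\gamma Tw}$. The conditional probability that $0\le\bar y_i<3/4$ is therefore at most
\[
\exp\big(-Tw(\tfrac34-47\gamma)\big)\le\e^{-2w}.
\]
The case $-3/4<\bar y_i\le0$ is symmetric.

For the second event, apply $\iota$ to the phases in the layers after $i$. This is an involution that preserves $\tilde\nu^{\otimes V(F)}$, and it affects the sum $\sum y_xy_{x'}$ only on the matching between layers $i$ and $i+1$. For $y,y'\in[-1,1]$ we have
\[
y+y'-1\le yy'\le1-y+y'.
\]
So the sum over the matching is at most $-w/2$ before the map is applied, and at least $w/2$ afterwards. Deleting the matching shows that $R_F$ changes by at most $2\gamma Tw$. The density thus increases by a factor of at least $\e^{(1-2\gamma)Tw}\ge\e^w$, which proves the bound.
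\end{proof}

\begin{proof}[Proof of (H2)]
Let $L$ be large, and let $w$ be the least even integer above $\log(100L)$. Then $G[F]$ has $n=\Theta(L\log L)$ vertices. Let $S_1$ and $S_L$ be the indicators of $\bar y_1>0$ and $\bar y_L>0$. By Lemma~\ref{lem:peierls}, a union bound, and the symmetry $\iota$, each of the outcomes $(S_1,S_L)=(0,0)$ and $(1,1)$ has probability at least $0.49$.

Now apply the readout to the output of a $\mathsf{LOCAL}$ algorithm with fewer than $(L-3)/2$ rounds. By property~1 of Lemma~\ref{lem:phase}, $S_1$ and $S_L$ depend on disjoint sets of random bits. So their joint probabilities satisfy $p_{00}p_{11}=p_{01}p_{10}$.

If the algorithm had error at most $1/4$, then $p_{00},p_{11}\ge0.24$ and $p_{01}+p_{10}\le0.27$. This is impossible, since $0.24^2>0.135^2$. Hence $\Omega(L)=\Omega(n/\log n)$ rounds are necessary, even if every vertex knows the whole instance.
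\end{proof}

\begin{proof}[Proof of (H3)]
Take $L=1$, so that $n=\Theta(w)$, and let $g(\sigma)=\E[\bar y_1\mid\sigma]$. By property~1 of Lemma~\ref{lem:phase}, changing one spin changes $g$ by at most $42/w$. The same property gives $\Var(\bar y_1\mid\sigma)\le21/w$.

For large $w$, Chebyshev's inequality shows that if $|g(\sigma)|\le1/2$, then $|\bar y_1|<3/4$ with conditional probability at least $1/2$. So Lemma~\ref{lem:peierls} gives $\mu(|g|\le1/2)\le2\e^{-w}$. By symmetry, the sets $\{g>1/2\}$ and $\{g<-1/2\}$ each have measure at least $1/3$.

A chain that changes at most $w/42$ spins per step must visit $\{|g|\le1/2\}$ to pass between these sets. Start it from $\mu(\cdot\mid g>1/2)$. By stationarity of $\mu$, it makes such a visit within $t$ steps with probability at most $6t\e^{-w}$. So it is at distance more than $1/4$ from $\mu$ whenever $t<\e^w/72$.
\end{proof}

Finally, suppose that the couplers are replaced by their Potts trees. Only finitely many different couplers occur, so $n$ changes by at most a constant factor. The partition function changes by an explicit factor, the law of the original spins is unchanged, and no distance between gadgets decreases. The readout depends only on the original spins, so all three arguments apply as they stand. This completes the proof of Theorem~\ref{thm:hard}. \qed

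\end{document}
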